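\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem*{MainThm}{Main Theorem}
\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Rem}[equation]{Remark}

\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
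\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\OI}{\mathrm{OI}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\title{The name space of wait-free renaming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least number $R(n)$ of names with which $n$ processes can solve wait-free renaming in read/write memory. Casta\~neda and Rajsbaum showed that $R(n)=2n-1$ precisely when $n$ is a prime power. We prove an upper bound for every $n$ in terms of digit sums in prime bases, which implies that $2n-R(n)$ tends to infinity on a set of density one. We also prove a lower bound according to which each process beyond a large prime costs three halves of a name. The two bounds meet: for every even $b$ and almost all primes $q$, we obtain $R(q+b)=2q-1+3b/2$. The upper bound is proved by stable homotopy theory and holds within a Freudenthal range. The lower bound comes from a cup product which appears just outside that range.
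\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the renaming problem of Attiya, Bar-Noy, Dolev, Peleg and Reischuk \cite{ABDPR}, each of $n$ asynchronous processes carries its own identifier from a large ordered set, and the processes must choose distinct names in $\{1,\ldots,M\}$. We consider the standard shared memory version. The processes communicate by reading and writing, identifiers may only be compared, and every process that keeps running must finish however many of the others crash. Let $R(n)$ be the least $M$ for which this is possible.

The original algorithm gives $R(n)\le 2n-1$. Herlihy and Shavit \cite{HS} translated the problem into combinatorial topology, and for some time $2n-1$ was believed to be optimal for all $n$. Casta\~neda and Rajsbaum \cite{CR10,CR12} then discovered that it is optimal exactly when $n$ is a prime power; otherwise $2n-2$ names suffice. Attiya, Casta\~neda, Herlihy and Paz \cite{ACHP} made this upper bound effective and showed that it is attained when $n-1$ is a prime power and $n$ is not. A new proof of the dichotomy has recently appeared in \cite{WF}. As far as we know, no published protocol uses fewer than $2n-2$ names for any $n$, and no other values of $R(n)$ have been determined.

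Our main result computes $R(n)$ at any fixed even distance above a typical prime.

\begin{MainThm}
Fix $b\ge0$. For all primes $q$ outside a set of relative density zero,
\[
2q-1+\lfloor 3b/2\rfloor\ \le\ R(q+b)\ \le\ 2q-1+\lceil 3b/2\rceil .
\]
In particular, $R(q+b)=2q-1+3b/2$ if $b$ is even. Thus, for every $s\ge1$, there are infinitely many $n$ with $R(n)=2n-s$.
\end{MainThm}

\subsection*{Further details}
The two inequalities are instances of more general theorems. Write $s_p(m)$ for the sum of the digits of $m$ in base $p$, and put
\[
D(m)\coloneqq\min_{p\text{ prime}}s_p(m),\qquad
\Theta(n)\coloneqq\min_{0\le k\le n,\ k\ne1}\bigl(D(n-k)+\lfloor k/2\rfloor\bigr).
\]

\begin{ThmAlpha}\label{thm:upper}
For every $n\ge1$ we have $R(n)\le 2n-\Theta(n)$.
\end{ThmAlpha}

If $n>1$ is not a prime power then $\Theta(n)\ge2$, so this contains the upper bound of \cite{CR12}. The inequality $D(n)\le D(n-k)+k$ gives $\Theta(n)\ge D(n)/2$. Hence, for each fixed $s$, renaming with $2n-s$ names is solvable for almost all $n$; see Remark~\ref{rem:density}.

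\begin{ThmAlpha}\label{thm:lower}
Let $q>1$ be a power of a prime $p$ and let $0\le b<p$. Then
\[
R(q+b)\ge 2q-1+\lfloor 3b/2\rfloor .
\]
\end{ThmAlpha}

This should be compared with the bound $2q-1+b$ obtained by letting $b$ processes finish before the others start. It shows that the coefficient $1/2$ in the definition of $\Theta$ cannot be increased. For example, taking $q=53$ and $q=181$, the two theorems give
\[
R(57)=111\qquad\text{and}\qquad R(187)=370.
\]
We do not determine $R(n)$ for every $n$. In particular, our lower bound argument does not apply to $n=aq+b$ with $a\ge2$.

\subsection*{Outline of the proof of Theorem \ref{thm:upper}}
If the processes were divided in advance into $r$ blocks, a block of size $m$ could be given $2m-1$ names of its own, and $2n-r$ names would suffice. For $r=2$ this underlies the reduction of renaming to weak symmetry breaking \cite{GRH}. No such division with $r\geq 2$ is symmetric. However, a Sylow $p$-subgroup of $\Sigma_n$ preserves one with $s_p(n)$ blocks, and we combine these divisions by a transfer argument. This use of Sylow subgroups goes back to \"Ozaydin's work on the Tverberg problem \cite{Oz}, and the function $D$ appears in Vassiliev's work on root finding \cite{Va}.

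The argument has three steps. We first show that a protocol can be extracted from any diagram of spaces satisfying a Cohen--Macaulay condition (Theorem~\ref{thm:criterion}). We then construct a diagram of \emph{spectra} satisfying this condition (Proposition~\ref{prop:stable}). Its homology is that of the invariant chains on a poset of divisions into blocks, and its existence rests on a coherent form of the binomial theorem over the sphere spectrum. Finally, we pass to infinite loop spaces. This preserves the Cohen--Macaulay condition in the Freudenthal range, which accounts for the term $\lfloor k/2\rfloor$.

\subsection*{Outline of the proof of Theorem \ref{thm:lower}}
Consider executions in which $k=2e+2$ processes run first and $q$ processes follow. If names are scarce, the presence of the latter forces certain functionals to vanish mod $p$ on cycles formed by $e+1$ of the former (Proposition~\ref{prop:vanishing}). This step is a relative version of the signed counting in \cite{CR10,AP}. The vanishing produces secondary classes of degree $e$. We multiply two of them and find, by a computation in exterior algebra, that the signed number of executions of the first $k$ processes is zero. But that number is $1$.

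\subsection*{Notation}
\begin{itemize}
\item We write $[n]=\{1,\ldots,n\}$, and $\Delta^V$ for the simplex with vertex set $V$. Posets are identified with their order complexes.
\item A spectrum or chain complex is \emph{$m$-connective} if its homotopy or homology vanishes below degree $m$. A map of spaces is \emph{$m$-connected} if its homotopy fibres are $(m-1)$-connected.
\item $\widetilde C(X)$ is the augmented chain complex of $X$. Thus $\widetilde C(\emptyset)$ is $\bbZ$ in degree $-1$.
\item $\OI$ is the category of finite totally ordered sets, possibly empty, and increasing injections. The sphere spectrum is $\bbS$.
\end{itemize}

\part{Topological foundations}

\section{Protocols}

\begin{Def}
A \emph{chromatic complex} is a simplicial complex $K$ with a colouring of its vertices which is injective on every simplex. We write $\tau|_J$ and $K|_J$ for the parts with colours in a set $J$. The \emph{standard chromatic subdivision} $\Ch K$ has a vertex $(v,\tau)$, of the same colour as $v$, for every $v\in\tau\in K$. Vertices $(v_i,\tau_i)$ of distinct colours span a simplex if the $\tau_i$ are nested and $v_i\in\tau_j$ implies $\tau_i\subseteq\tau_j$.
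\end{Def}

\begin{Rem}\label{rem:ch}
The complex $\Ch^N K$ is a geometric subdivision of $K$, and for finite $K$ its mesh tends to zero \cite{HKR}. The \emph{carrier} of one of its simplices is the smallest simplex of $K$ containing it. Two further facts follow directly from the definition.
\begin{enumerate}
\item The link of $(v,\{v\})$ in $\Ch K$ is the chromatic subdivision of the link of $v$.
\item The rule $(v,\tau)\mapsto(v,\tau|_J)$ is a map $(\Ch K)|_J\to\Ch(K|_J)$. Iteration gives colour-preserving \emph{projections} $(\Ch^N\Delta^V)|_J\to\Ch^N\Delta^J$, compatible with the faces of $\Delta^V$.
\end{enumerate}
\end{Rem}

Renaming is solvable if and only if there is a protocol in the following sense; see \cite{HS,BG} and \cite[Chapter 12]{HKR}. We use nothing else about the model of computation.

\begin{Def}
A \emph{protocol} for $n$ processes and $M$ names is a labelling of the vertices of some $\Ch^N\Delta^{[n]}$, $N\geq1$, by \emph{names} in $[M]$, subject to two conditions. It is injective on every simplex, and it is preserved by the isomorphism $\Ch^N\Delta^S\cong\Ch^N\Delta^{S'}$ induced by any increasing bijection between subsets $S,S'\subseteq[n]$.
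\end{Def}

\begin{Lem}\label{lem:monotone}
We have $R(n+1)\ge R(n)+1$.
\end{Lem}

\begin{proof}
By Remark~\ref{rem:ch}(1), the link of the corner of colour $n+1$ is a protocol for $n$ processes. It does not use the name of that corner.
\end{proof}

\begin{Not}\label{not:words}
Fix a protocol. For a word $u$ of at most $n$ distinct letters, let $P_u$ be the labelled complex $\Ch^N\Delta^{[|u|]}$ with its colours replaced, in order, by the letters of $u$. If $u'$ is a subword of $u$, then $P_{u'}$ is a face of $P_u$, compatibly with names. Put
\[
[u]\coloneqq\sum_{\tau}\sgn(\tau)\,\tau ,
\]
where $\tau$ runs over the facets of $P_u$ and $\sgn(\tau)=\pm1$ according as the colour map from $\tau$ to the ambient simplex preserves or reverses orientation. For the empty word, $[u]$ is the empty simplex.
\end{Not}

\begin{Lem}\label{lem:marginal}
Deleting the vertex of colour $i$ from each term of $[u]$ gives $[u\setminus i]$.
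\end{Lem}

\begin{proof}
An interior simplex of codimension one lies in two facets, of opposite signs. A boundary simplex lacking only the colour $i$ is a facet of $P_{u\setminus i}$. It lies in one facet of $P_u$, which has the same sign.
\end{proof}

\section{Protocols from Cohen--Macaulay diagrams}

\begin{Def}
A \emph{covered space} on a finite set $V$ is a space $X$ with open subsets $U_i$ and locally constant functions $\nu_i\colon U_i\to[M]$ for $i\in V$. Put $U_I=\bigcap_{i\in I}U_i$, with $U_\emptyset=X$. We call $X$ \emph{Cohen--Macaulay} if
\[
U_I\cap\bigcup_{j\in J}U_j\longrightarrow U_I
\]
is $(|J|-1)$-connected for all $I,J\subseteq V$ with $J\ne\emptyset$. This is automatic if $I$ meets $J$.
\end{Def}

\begin{Def}
Let $K$ be a finite semisimplicial set, and let $V(\kappa)$ be the ordered set of vertex positions of a simplex $\kappa$. A \emph{system} on $K$ consists of covered spaces $X_\kappa$ on $V(\kappa)$ and functorial maps $X_{\kappa'}\to X_\kappa$ for the face inclusions, carrying each $U_i$ into the corresponding $U_i$ and preserving $\nu_i$. A \emph{section} is a compatible family of maps $f_\kappa\colon\Delta^{V(\kappa)}\to X_\kappa$.

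Gluing the complexes $\Ch^N\Delta^{V(\kappa)}$ gives a semisimplicial set $\Ch^NK$. If its simplex $\rho$ has carrier $\kappa$, we identify $V(\rho)\subseteq V(\kappa)$ with the set of colours of $\rho$.
\end{Def}

The next proof adapts the convergence algorithm of Borowsky and Gafni \cite{BG,SHG}.

\begin{Prop}\label{prop:convergence}
Suppose that a system of Cohen--Macaulay covered spaces on $K$ has a section $f$. Then the vertices of some $\Ch^NK$ have a labelling with the following property. For every $\kappa$ and every simplex $\tau$ of $\Ch^N\Delta^{V(\kappa)}$, there is a point $x$ in the path component of $X_\kappa$ containing the image of $f_\kappa$ such that, for each vertex of $\tau$, of colour $i$ say, $x\in U_i$ and the label is $\nu_i(x)$.
\end{Prop}

\begin{proof}
We use induction on $d=\dim K$, starting with the empty complex. The inclusion $\bigcup_iU_i\to X_\kappa$ is $(\dim\kappa)$-connected. After a homotopy of the section, constructed skeleton by skeleton, we may thus assume that each $f_\kappa$ lands in $\bigcup_iU_i$.

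For $i\in V(\kappa)$, let $\Omega_i^\kappa$ consist of those $t\in\Delta^{V(\kappa)}$ for which $i\in V(\kappa_0)$ and $f_{\kappa_0}(t)\in U_i$, where $\kappa_0$ is the face containing $t$ in its interior. These sets are compatible with faces and cover $\Delta^{V(\kappa)}$. They are open, because $f_{\kappa'}(t)\in U_i$ for every face $\kappa'\supseteq\kappa_0$. For a simplex $\rho$ of $L=\Ch^NK$ with carrier $\kappa$, put
\[
I_\rho\coloneqq\{i\in V(\kappa)\mid \rho\subseteq\Omega_i^\kappa\}.
\]
If $\rho'$ is a face of $\rho$ then $I_\rho\subseteq I_{\rho'}$. Call a vertex $v$ of $L$ \emph{decided} if $i\in I_\rho$ whenever $v$ occurs as the vertex of colour $i$ of a simplex $\rho$.

For large $N$, every $d$-simplex of $L$ has a decided vertex. Indeed, for $t$ interior to $\kappa_0$, choose $i$ with $t\in\Omega_i^{\kappa_0}$. Choose $\eps>0$ such that, for every occurrence of $\kappa_0$ as a face of some $\kappa$, the $3\eps$-ball about $t$ lies in $\Omega_i^\kappa$ and the coordinates of $\kappa_0$ are positive on it. Finitely many of the $\eps$-balls cover all the simplices. Take the mesh smaller than their radii. A $d$-simplex meeting such a ball has a vertex of colour $i$. The carrier of this vertex contains $\kappa_0$, so every simplex through it lies in one of the $3\eps$-balls about $t$, and the vertex is decided.

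The simplices without decided vertices therefore form a subcomplex $L'$ of dimension less than $d$. For $\rho\in L'$ with carrier $\kappa$, let $X'_\rho=U_{I_\rho}\subseteq X_\kappa$, with the open subsets $U_{I_\rho}\cap U_j$ for $j\in V(\rho)$. This is a system of Cohen--Macaulay covered spaces on $L'$, and $f$ restricts to a section. By induction we obtain a labelling of some $\Ch^{N'}L'$.

Now let $\rho$ be any simplex of $L$, with carrier $\kappa$, and let $\rho'$ be the face spanned by its undecided vertices. Consider a vertex of colour $i$ in $\Ch^{N'}\Delta^{V(\rho)}$. If the vertex $v$ of $\rho$ with colour $i$ is decided, give it the label $\nu_i(f(v))$. Otherwise give it the label of its projection to $\Ch^{N'}\Delta^{V(\rho')}$. These rules are compatible with faces.

Let $\tau$ be a simplex of $\Ch^{N'}\Delta^{V(\rho)}$. The labels of its projection are realized at a point of $X'_{\rho'}$; let $x$ be the image of this point in $X_\kappa$. If the projection is empty, take any $x\in f(\rho)$. In both cases $x$ lies in the path component of $U_{I_\rho}$ containing $f(\rho)$. The colours of the decided vertices of $\rho$ belong to $I_\rho$, so $x$ also realizes the remaining labels of $\tau$.
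\end{proof}

\begin{Def}\label{def:cm}
Fix $n$ and $M$. Let $\cC$ be the category of pairs $(S,\sigma)$, where $S\in\OI$ has at most $n$ elements and $\sigma$ is a partially defined injection from $S$ to $[M]$. A morphism $(S,\sigma)\to(S',\sigma')$ is an increasing injection $\alpha\colon S\to S'$ with $\sigma'\subseteq\alpha_*\sigma$. For a functor $B$ on $\cC$ and a nonempty set $J\subseteq S\setminus\dom\sigma$, consider
\begin{equation}\label{eq:latching}
L_JB(S,\sigma)\coloneqq\hocolim_{\tau\supsetneq\sigma,\ \dom\tau\subseteq\dom\sigma\cup J}B(S,\tau)\longrightarrow B(S,\sigma).
\end{equation}
A functor to spaces is \emph{Cohen--Macaulay at level $k$} if this map is $(|J|-1)$-connected for all $\sigma$ and $J$ whenever $|S|=k$. For a functor to spectra we require its cofibre to be $|J|$-connective.
\end{Def}

\begin{Thm}\label{thm:criterion}
Let $B$ be a functor from $\cC$ to spaces which is Cohen--Macaulay at the levels $2,\ldots,n$. Suppose that some point of $B(\emptyset,\emptyset)$ and some point of $B([1],\sigma)$, with $\sigma\ne\emptyset$, map to the same component of $B([1],\emptyset)$. Then $R(n)\le M$.
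\end{Thm}

\begin{proof}
We may assume that $B$ is a strict functor. At levels $0$ and $1$, retain only what lies over the given component of $B([1],\emptyset)$. Then $B$ is Cohen--Macaulay at level $1$ as well, and $B(\emptyset,\emptyset)$ is nonempty.

Let $X_S$ be the Bousfield--Kan homotopy colimit of $\sigma\mapsto B(S,\sigma)$. Let $U_i$ be the open set of points lying over open simplices $\sigma_0\supset\cdots\supset\sigma_m$ with $i\in\dom\sigma_0$, and put $\nu_i=\sigma_0(i)$. Then $\nu_i\ne\nu_j$ on $U_i\cap U_j$ for $i\ne j$.

Let $I$ and $J$ be disjoint. Linear deformation in the barycentric coordinates retracts $U_I$ onto the homotopy colimit over those $\sigma$ whose domain contains $I$. It likewise retracts $U_I\cap\bigcup_{j\in J}U_j$ onto the homotopy colimit over those whose domain also meets $J$. Restricting $\sigma$ to $I$, respectively to $I\cup J$, shows by cofinality that the inclusion of these open sets is equivalent to the disjoint union of the maps \eqref{eq:latching} over all $\sigma$ with domain $I$. Hence $X_S$ is Cohen--Macaulay.

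The $X_S$ form a system on the semisimplicial set $K$ with one simplex in each dimension $0,\ldots,n-1$. A point of $B(\emptyset,\emptyset)$ gives a section consisting of constant maps. A labelling of $\Ch^NK$ is the same as a labelling of $\Ch^N\Delta^{[n]}$ preserved by increasing bijections. The one supplied by Proposition~\ref{prop:convergence} is injective on simplices, since $\nu_i\ne\nu_j$.
\end{proof}

\part{The upper bound}

In this part we fix $n$ and $s\ge1$, and put
\[
M\coloneqq2n-s,\qquad e_k\coloneqq k+D(n-k)-s\quad(0\le k\le n).
\]
We regard $\Sigma_{n-k}$ as the subgroup of $\Sigma_n$ fixing $[k]$ pointwise.

\section{The poset of allocations}

\begin{Def}
A \emph{type} is a sequence $Q=((n_1,N_1),\ldots,(n_r,N_r))$ of positive integers $n_j$ with sum $n$ and disjoint sets $N_j\subseteq[M]$ with $|N_j|\ge2n_j-1$. We write $Q\le Q'$ if $Q'$ arises by merging consecutive terms, which adds their sizes and unites their name sets, and by enlarging name sets.

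An \emph{allocation} of type $Q$ is a function $w\colon[n]\to[r]$ with $|w^{-1}(j)|=n_j$. Its fibres are called \emph{blocks}. The same operations make the allocations into a poset $A$, on which $\Sigma_n$ acts. For a partial injection $\sigma$ from $[k]$ to $[M]$, let $A_\sigma\subseteq A$ be the upward closed set on which $\sigma(i)\in N_{w(i)}$ for all $i\in\dom\sigma$.
\end{Def}

\begin{Def}
Let $P$ be a finite poset with a monotone \emph{support} map to the subsets of a finite set $\Omega$. Let $P(N)$ consist of the elements with support in $N$. For $m\geq0$, we say that $P$ has \emph{demand $m$} if $\widetilde C(P(N))$ is $(|N|-m)$-connective for every $N\subseteq\Omega$.
\end{Def}

\begin{Lem}\label{lem:demand}
If $P_1$ and $P_2$ have demands $m_1$ and $m_2$, then the poset $P$ of pairs with disjoint supports has demand $m_1+m_2$. Here the support of a pair is the union of the two supports.
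\end{Lem}

\begin{proof}
Let $G(N')$ be the chain complex of $P_1(N')$ relative to the elements with strictly smaller support. It is the total cofibre of the cube $N''\mapsto C(P_1(N''))$, $N''\subseteq N'$. If $N'\ne\emptyset$, we may replace chains by augmented chains in this cube, so $G(N')$ is $(|N'|-m_1)$-connective. This also holds for $N'=\emptyset$, since $m_1\ge0$.

Filter the projection $C(P(N))\to C(P_1(N))$ by the support of the first coordinate. Its fibre has graded pieces $G(N')\otimes\widetilde C(P_2(N\setminus N'))$, which are $(|N|-m_1-m_2)$-connective. So is $\widetilde C(P_1(N))$, and the claim follows.
\end{proof}

\begin{Prop}\label{prop:fixed}
If $H\le\Sigma_{n-k}$ has $j$ orbits on $[n]$, then $\widetilde C(A_\sigma^H)$ is $(j-s)$-connective.
\end{Prop}

\begin{proof}
An allocation is fixed by $H$ precisely when its blocks are unions of orbits. For a nonempty set $T$ of orbits, let $P_T$ be the poset of $H$-fixed allocations of the processes in $\bigcup T$ which give each of these processes $i\in\dom\sigma$ the name $\sigma(i)$ in its block, and use no other name from $\im\sigma$. Its support is the set of names used from $\Omega=[M]\setminus\im\sigma$. We claim that $P_T$ has demand
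\[
m(T)\coloneqq\sum_{O\in T}\bigl(2|O|-1-|O\cap\dom\sigma|\bigr).
\]
For the set of all orbits, $|\Omega|-m(T)=j-s$, so this proves the proposition.

We use induction on $t=|T|$. Let $N\subseteq\Omega$ and $e=|N|-m(T)$. If $e\ge t-1$, there are enough names for a single block, and $P_T(N)$ has a greatest element. Otherwise every allocation has at least two blocks. If $t=1$, the poset is then empty and $e\le-1$, as required.

If $t\ge2$, then $P_T(N)$ maps to the poset of ordered partitions $\pi$ of $T$ with at least two parts, which is a sphere $S^{t-2}$. The preimage of the refinements of $\pi=(T_1,\ldots,T_r)$ is the poset of tuples in $P_{T_1}\times\cdots\times P_{T_r}$ with disjoint supports in $N$. By induction and Lemma~\ref{lem:demand}, its augmented chains are $e$-connective. Since $P_T(N)$ is the homotopy colimit of these preimages, the fibre of $C(P_T(N))\to C(S^{t-2})$ is $e$-connective. As $t-2\ge e$, the claim follows.
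\end{proof}

\begin{Prop}\label{prop:invariants}
The complex of invariants $\widetilde C(A_\sigma)^{\Sigma_{n-k}}$ is $e_k$-connective.
\end{Prop}

\begin{proof}
After localization at $p$, the transfer makes it a retract of $\widetilde C(A_\sigma)^P$, where $P$ is a Sylow $p$-subgroup of $\Sigma_{n-k}$. The orbits of any $H\le P$ have $p$-power size, so there are at least $k+s_p(n-k)$ of them on $[n]$. By Proposition~\ref{prop:fixed}, the bounded complex of projective coefficient systems $P/H\mapsto\widetilde C(A_\sigma^H)$ is $e_k$-connective. It is therefore chain homotopy equivalent to a complex of projectives concentrated in degrees $\ge e_k$. Tensoring over the orbit category with $P/H\mapsto\bbZ[P/H]^P$ gives $\widetilde C(A_\sigma)^P$, which is thus $e_k$-connective.
\end{proof}

\section{The binomial theorem over the sphere}

Our next task is to realize these invariant chains by a diagram of spectra. Their differentials involve binomial coefficients, which must be lifted coherently.

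\begin{Cons}
Presheaves of spectra on $\OI$ have two products,
\[
(X\circ Y)(S)=\bigoplus_{S=I\sqcup J,\ I<J}X(I)\otimes Y(J),\qquad
(X\boxtimes Y)(S)=\bigoplus_{S=I\sqcup J}X(I)\otimes Y(J).
\]
Restriction to $S'\subseteq S$ sends the summand $(I,J)$ to the summand $(I\cap S',J\cap S')$. The two products have the same unit $\mathbf 1$. We work with presheaves carrying an additional $\bbN$-grading, called the \emph{weight}. The inclusion of summands
\[
(X\boxtimes Y)\circ(X'\boxtimes Y')\to(X\circ X')\boxtimes(Y\circ Y')
\]
makes the $\boxtimes$-product of two associative $\circ$-algebras into a $\circ$-algebra. All of this is defined strictly in symmetric spectra and preserves equivalences between objectwise flat presheaves. Hence the $\infty$-category of weighted $\circ$-algebras is monoidal under $\boxtimes$, and the forgetful functor is monoidal.

Let $c_a(S)=\bbS$ if $|S|\le a$ and $c_a(S)=0$ otherwise, with identities as the nonzero restriction maps. Denote the generator by $x^{a-|S|}y^{|S|}$. Multiplication of monomials makes $c=(c_a)_{a\ge0}$ a $\circ$-algebra, in which $y$ restricts to $x$.
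\end{Cons}

\begin{Lem}\label{lem:presentation}
For a weighted $\circ$-algebra $K$, write $K_{a,k}=\Omega^\infty K_a([k])$. The space $\Map(c,K)$ of algebra maps is naturally the homotopy pullback of
\[
K_{1,1}\longrightarrow K_{2,1}\times_{K_{2,0}}K_{2,1}\longleftarrow K_{2,1}.
\]
The right map is the diagonal. The left map sends $Y$, with restriction $X\in K_{1,0}$, to $(XY,YX)$.
\end{Lem}

\begin{proof}
We work with presheaves of spaces. Let $h_0\subseteq h_1$ be represented by $\emptyset$ and $[1]$, and let $T$ denote the free monoid for $\circ$. Then $T(h_1)$ consists of the words in $x$ and $y$. Form the homotopy pushout of monoids
\[
T(h_1)\longleftarrow T(h_1\sqcup_{h_0}h_1)\longrightarrow T(h_1),
\]
where the left map classifies $xy$ and $yx$, and the right map is the fold map. This pushout maps to the commutative monoid of monomials, and it suffices to show that the map is an equivalence.

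Forgetting the restriction maps is conservative, monoidal and preserves colimits. After doing so, the pushout is the free monoid on $x,y$ with a path from $xy$ to $yx$ freely attached. Its component over $x^ay^b$ is the cube complex of lattice paths in an $a\times b$ rectangle, with cubes given by disjoint corner flips. This complex is contractible: regarding the paths as Young diagrams, collapse the flips of one box at a time, starting from the outer corner.
\end{proof}

\begin{Prop}\label{prop:coalgebra}
The algebra $c$ admits a coherently coassociative and counital comultiplication $c\to c\boxtimes c$, given on $\pi_0$ by $x\mapsto x_1+x_2$ and $y\mapsto y_1+y_2$.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:presentation}, $\Map(c,\mathbf 1)$ is contractible, which gives the counit. Moreover, evaluation at $y$ is an equivalence $\Map(c,c)\simeq\Omega^\infty\bbS$.

Let $K=c\boxtimes c$ and $Y=y_1+y_2$. The restriction $K_2([1])\to K_2(\emptyset)$ sends the sphere $x_iy_j$ to the sphere $x_ix_j$, so it has a section. Thus $\pi_0(K_{2,1}\times_{K_{2,0}}K_{2,1})$ embeds in $\pi_0K_{2,1}\times\pi_0K_{2,1}$. Since $XY=YX$ in $\pi_0K_{2,1}$, Lemma~\ref{lem:presentation} provides an algebra map $c\to c\boxtimes c$ sending $y$ to $Y$. Its two composites with the counit fix $y$, so they are homotopic to the identity. This is a unital $A_2$-structure on $c$ in the opposite category.

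We now use Stasheff's obstruction theory \cite{St}, in the form given in \cite[\S\S4.1.4--4.1.6]{HA}. Extending a unital $A_{r-1}$-structure to a unital $A_r$-structure amounts to solving a lifting problem for the inclusion of the boundary of the associahedron against
\begin{equation}\label{eq:stasheff}
\Map(c,c^{\boxtimes r})\longrightarrow\lim_{J\subsetneq[r]}\Map(c,c^{\boxtimes J}),
\end{equation}
where the maps in the cube are induced by the counit. The total fibre of the cube $J\mapsto c^{\boxtimes J}$ is concentrated in weights $\ge r$. Lemma~\ref{lem:presentation} involves only weights $1$ and $2$. Hence \eqref{eq:stasheff} is an equivalence for $r\ge3$, and the structure extends to an $A_\infty$-structure.
\end{proof}

\begin{Cons}\label{cons:F}
For a presheaf $X$ on $\OI$ and $N\subseteq[M]$, let $X[N]$ be the presheaf on $\cC$ whose value at $(S,\sigma)$ is $X(S)$ if $\im\sigma\subseteq N$, and $0$ otherwise. The formula for $\boxtimes$ extends to presheaves on $\cC$ by restricting $\sigma$ to $I$ and $J$. Projection onto summands gives strictly compatible maps
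\[
X[N']\to X[N]\quad(N\subseteq N'),\qquad (X\boxtimes Y)[N\cup N']\to X[N]\boxtimes Y[N'].
\]
Together with Proposition~\ref{prop:coalgebra}, they make $c_{n_1}[N_1]\boxtimes\cdots\boxtimes c_{n_r}[N_r]$ a contravariant functor of the type $Q$, with a compatible map from $c_n[[M]]$. Let $F_Q$ be its objectwise Spanier--Whitehead dual, a covariant functor on $\cC$. Since $c_n[[M]]$ is constant, we obtain
\[
F\coloneqq\hocolim_QF_Q\longrightarrow\bbS .
\]
Write $\overline F$ for the fibre of this map. Explicitly, $F_Q(S,\sigma)$ is a sum of spheres $\bbS$ indexed by the functions $w\colon S\to[r]$ such that $|w^{-1}(j)|\le n_j$ for all $j$ and $\sigma(i)\in N_{w(i)}$ for all $i\in\dom\sigma$.
\end{Cons}

\begin{Rem}\label{rem:chessboard}
The $a\times b$ \emph{chessboard complex} has the partial injections from $[a]$ to $[b]$ as its simplices. By \cite{BLVZ} it is $(\nu-2)$-connected, where $\nu=\min(a,b,\lfloor(a+b+1)/3\rfloor)$.
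\end{Rem}

\begin{Prop}\label{prop:stable}
The functor $F$ has the following properties.
\begin{enumerate}
\item It is Cohen--Macaulay at every level.
\item The homology of $F([k],\sigma)$ is that of $C(A_\sigma)^{\Sigma_{n-k}}$, compatibly with the augmentations to $\bbZ$.
\item The spectrum $\overline F([k],\sigma)$ is $e_k$-connective.
\end{enumerate}
\end{Prop}

\begin{proof}
For $F_Q$, the cofibre of \eqref{eq:latching} is a sum over the functions $w$ above. The summand for $w$ is the unreduced suspension of a join of chessboard complexes of sizes $a_j\times b_j$, where
\[
a_j=|J\cap w^{-1}(j)|,\qquad b_j=|N_j|-|\dom\sigma\cap w^{-1}(j)|\ge2a_j-1 .
\]
By Remark~\ref{rem:chessboard} the join is $(|J|-2)$-connected, so the cofibre is $|J|$-connective. Colimits preserve connectivity, and (1) follows.

For (2), identify $w\colon[k]\to[r]$ with the sum of all allocations of type $Q$ extending it. These form one $\Sigma_{n-k}$-orbit. Thus the homology of $F_Q([k],\sigma)$, which lies in degree zero, is the group of invariant linear combinations of allocations of type $Q$ in $A_\sigma$. Suppose two blocks are merged which have $a$ and $b$ elements outside $[k]$. This sends an orbit sum to $\binom{a+b}{a}$ times an orbit sum. The same number is the coefficient of $x_1^ax_2^b$ in $(x_1+x_2)^{a+b}$, so the identification is natural in $Q$ and respects the augmentations. A chain in $A_\sigma$ is determined by its least element and its chain of types. The complex computing the homology of the homotopy colimit is therefore $C(A_\sigma)^{\Sigma_{n-k}}$.

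Finally, $\overline F$ is bounded below, so (3) follows from (2), Proposition~\ref{prop:invariants} and the Hurewicz theorem.
\end{proof}

\section{Destabilization}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Take $s=\Theta(n)$. Since $R(n)\le2n-1$, we may assume $s\ge2$. The definition of $\Theta$ gives
\begin{equation}\label{eq:range}
e_0\ge0,\qquad 2e_k\ge k\quad(2\le k\le n).
\end{equation}
The case $k=n$ shows that $n\ge2s$, so $M\ge n+2$. Let $B$ be the fibre of $\Omega^\infty F\to\Omega^\infty\bbS$ over $1$. We verify the hypotheses of Theorem~\ref{thm:criterion}.

Let $|S|=k\ge2$. The space $B(S,\sigma)$ is nonempty, and a choice of base point identifies it with $\Omega^\infty\overline F(S,\sigma)$. This choice also identifies the natural map $\Sigma^\infty_+B(S,\sigma)\to F(S,\sigma)$ with the sum of the identity of $\bbS$ and the counit
\[
\Sigma^\infty\Omega^\infty\overline F(S,\sigma)\longrightarrow\overline F(S,\sigma).
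\]
By the Freudenthal theorem, the fibre of this counit is $2e_k$-connective. Since $|J|\le k\le2e_k$, Proposition~\ref{prop:stable}(1) shows that $\Sigma^\infty_+B$ is Cohen--Macaulay at level $k$. In other words, the relative homology of
\[
L_JB(S,\sigma)\longrightarrow B(S,\sigma)
\]
vanishes below degree $|J|$. For $|J|=1$, this says that the map is $0$-connected. For $|J|=2$, the source is connected and the map is onto on $H_1$. It is then onto on $\pi_1$, since the target has abelian fundamental group. For $|J|\ge3$ we have $e_k\ge2$, so all the spaces $B(S,\tau)$ are simply connected. The indexing poset of $L_J$ is a chessboard complex of size at least $3\times5$, which is simply connected by Remark~\ref{rem:chessboard}. Hence the source is simply connected as well, and the relative Hurewicz theorem applies. Thus $B$ is Cohen--Macaulay at level $k$.

It remains to treat levels $0$ and $1$. The components of $B(S,\sigma)$ correspond to the elements of $\pi_0F(S,\sigma)$ of augmentation $1$, because any such element splits the map to $\bbS$. We compute with Proposition~\ref{prop:stable}(2), under which the maps in question are induced by inclusions of complexes.

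For each prime $p\le n$, choose a type $Q_p$ whose sizes are the $s_p(n)$ powers of $p$ in the base $p$ expansion of $n$. This is possible because $s_p(n)\ge s$. If there is a block of size one, give the name $1$ to such a block. The allocations of type $Q_p$ form an orbit whose stabilizer contains a Sylow $p$-subgroup of $\Sigma_n$. The sizes of these orbits therefore have greatest common divisor $1$. Some integral combination $\beta$ of the orbit sums then defines a component of $B(\emptyset,\emptyset)$.

Let $\sigma$ be the assignment $1\mapsto1$. We must show that $\beta$ is homologous in $C(A)^{\Sigma_{n-1}}$ to a chain in $A_\sigma$. It suffices to treat the $\Sigma_{n-1}$-orbit sum of one allocation $w$ of type $Q_p$. Let $H$ be its stabilizer in $\Sigma_{n-1}$. If $H$ has more than $s$ orbits on $[n]$, then $A^H$ is connected and $A_\sigma^H$ is nonempty by Proposition~\ref{prop:fixed}. The transfer from $H$ of a path from $w$ to $A^H_\sigma$ gives the homology. Otherwise $w$ has exactly $s$ blocks, one of which is $\{1\}$. A second block of size one would give $D(n-2)\le s-2$, contrary to \eqref{eq:range}. So the block $\{1\}$ has the name $1$, and $w$ already lies in $A_\sigma$.
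\end{proof}

\part{The lower bound}

Let $q>1$ be a power of $p$, let $e\geq0$, and suppose that $k\coloneqq2e+2<p$. In the next two sections we assume, for a contradiction, that there is a protocol with
\[
n=q+k\ \text{ processes}\qquad\text{and}\qquad M=2q+3e+1\ \text{ names}.
\]
All chains have coefficients in $\bbF=\bbF_p$. Since $k!$ is invertible, chain maps and homotopies constructed by acyclic carriers can be made $\Sigma_k$-equivariant by averaging.

\section{A vanishing theorem for cycles}

\begin{Cons}
Glue the complexes $P_u$ of Notation~\ref{not:words} along their common faces, for all words $u$ of distinct letters from $[k]$. The result is a chromatic complex $W$ with colours $[k]$. The group $\Sigma_k$ acts on $W$ and preserves names. If $u$ avoids a set $G\subseteq[k]$, then $\Sigma_G$ fixes $P_u$ pointwise.

The complex $W$ subdivides the complex of injective words, which is shellable \cite{BW}. The Cohen--Macaulay property over a field is a topological invariant \cite{Mu}. Hence the link of every simplex of $W$, including the empty one, has reduced homology only in its top dimension.

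Call a colour \emph{free} for $\sigma\in W$ if it does not occur in $\sigma$. Let $Z(\sigma)$ be the space of linear combinations $z=\sum z(\tau)\tau$ of facets containing $\sigma$ which become zero when any one free colour is deleted. This is the top reduced homology of the link of $\sigma$. If $\sigma'\supseteq\sigma$, the part of $z$ containing $\sigma'$ lies in $Z(\sigma')$.
\end{Cons}

\begin{Def}
Choose $k$ disjoint ordered pairs of names $(c_l,c'_l)$, $l\in[k]$. A simplex of $W$ is \emph{admissible} if its names lie in these pairs, with at most one in each. For an admissible facet $\tau$, let $\omega(\tau)=(-1)^j$, where $j$ is the number of primed names in $\tau$. For other facets put $\omega(\tau)=0$.
\end{Def}

\begin{Prop}\label{prop:vanishing}
If $\sigma$ has more than $e$ free colours and $z\in Z(\sigma)$, then $\sum_\tau z(\tau)\omega(\tau)=0$.
\end{Prop}

\begin{proof}
By decomposing $z$, we may assume that the set $E$ of free colours has exactly $e+1$ elements. We may also assume that $\sigma$ is admissible. The set $\Omega$ of names not used by $\sigma$ has $2q+2e$ elements. For $X\subseteq\Omega$, let $z(X)$ be the sum of the coefficients of those facets whose free colours all have names in $X$. We claim that
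\begin{equation}\label{eq:slice}
z(X)=0\qquad\text{if }|X|=q+e.
\end{equation}

Let $u$ be a word of length $k$ with $\sigma\in P_u$. The facets of $P_u$ containing $\sigma$ are connected through interior faces of codimension one containing $\sigma$. Each such face lies in exactly two facets of $W$. Hence $z(\tau)=\lambda_u\sgn(\tau)$ on these facets, for a constant $\lambda_u$.

Let $T$ be a word of $q$ new letters. For a subword $T'$, let $z_{T'}$ be the sum over these $u$ of $\lambda_u$ times the part of $[uT']$ containing $\sigma$. We regard it as a linear functional on functions of the names of $E\cup T'$. Lemma~\ref{lem:marginal} has two consequences.
\begin{enumerate}
\item On functions of the names of $E\cup T'$, the functionals $z_T$ and $z_{T'}$ agree. By the symmetry of the protocol, the latter depends only on the length of $T'$.
\item The functional $z_T$ vanishes on functions independent of some $i\in E$. Indeed, after deleting $i$, the word $u'T$ occurs with coefficient $\sum_{u\setminus i=u'}\lambda_u$. This is zero whenever $\sigma\in P_{u'}$, because $z\in Z(\sigma)$.
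\end{enumerate}
Let $a_i$ be the indicator that the name of $i$ lies in $X$. Neither $X$ nor $\Omega\setminus X$ can hold $q+e+1$ distinct names. Therefore $z_T$ kills both $\prod_{E\cup T}a_i$ and $\prod_{E\cup T}(1-a_i)$. By (2), the second statement says that $z_T$ kills $\prod_Ea_i\prod_T(1-a_i)$. Expand the last product. By (1), the terms of degree $j$ in $T$ all have the same value, and there are $\binom qj$ of them. This is zero in $\bbF$ for $0<j<q$, and the term with $j=q$ vanishes by the first statement. The remaining term is $z(X)$, which proves \eqref{eq:slice}.

Exactly $e+1$ of the pairs are unused by $\sigma$. Fix $q-1$ names in $\Omega$ outside these pairs, and add one name from each of the pairs to obtain a set $X$. The sum of \eqref{eq:slice} over all such choices, with a factor $-1$ for each primed choice, is $\pm\sum_\tau z(\tau)\omega(\tau)$.
\end{proof}

\section{The quadratic obstruction}

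\subsection*{Two chain complexes}

\begin{Not}
For $E\subseteq[k]$, let $\Lambda(E)$ be the exterior algebra on $\bbF^E\subseteq\bbF^k$, with basis $\eps_J$ for $J\subseteq E$. Give it the derivation $\partial$ with $\partial\eps_i=1$. Let $V_E\subseteq\bbF^E$ be the space of vectors with sum zero, and put $V=V_{[k]}$. If $E\ne\emptyset$, then $\Lambda(E)$ is acyclic and its $j$-cycles are $\Lambda^jV_E$.

Let $r_i\in V$ be the orthogonal projection of $\eps_i$, and let $r_E$ be the average of the $r_i$ over a nonempty set $E$. The tensor
\[
\Pi_E\coloneqq\sum_{i\in E}(r_i-r_E)\otimes(r_i-r_E)
\]
is the orthogonal projector onto $V_E$. Put $\Pi_\emptyset=0$ and $\Pi=\Pi_{[k]}$. Note that
\begin{equation}\label{eq:rankone}
\Pi-\Pi_{[k]\setminus i}=\tfrac{k}{k-1}\,r_i\otimes r_i .
\end{equation}
We shall use the subcomplexes
\[
\cA(E)\coloneqq\Lambda^{\le e}(E),\qquad
\cB(E)\coloneqq\bigl(\Lambda^{\le e}(E)\otimes V_E\bigr)\oplus\bigoplus_{J\subseteq E,\ |J|=e+1}\eps_J\otimes V_J
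\]
of $\Lambda(E)$ and $\Lambda(E)\otimes V_E$, where $V_E$ is placed in degree zero. For $E\ne\emptyset$ both are $e$-connective, and $H_e\cA(E)=\Lambda^eV_E$. Exterior multiplication defines a map
\[
\alpha\colon H_e\cB(E)\longrightarrow\Lambda^{e+1}V_E .
\]
It is well defined because $\Lambda^{e+1}V_J=0$ when $|J|=e+1$.
\end{Not}

\begin{Cons}\label{cons:phi}
Let $C(\sigma)$ be the chain complex of the poset of simplices of $W$ containing $\sigma$. This poset is a cone. Its filtration by dual blocks gives the complex
\[
Z_{\ge\sigma}=\bigoplus_{\sigma'\supseteq\sigma}\eps_{J(\sigma')}\otimes Z(\sigma'),
\]
where $J(\sigma')$ is the set of free colours. The differential sends $\eps_J\otimes z$ to $\partial\eps_J\otimes z$, with the term $\eps_{J\setminus i}\otimes z$ decomposed according to the vertex of colour $i$. Since all links have homology only in the top dimension, $Z_{\geq\sigma}$ has the homology of a point. By acyclic carriers there is an equivariant, augmentation-preserving chain map $C(\emptyset)\to Z_{\ge\emptyset}$ which carries each $C(\sigma)$ into $Z_{\ge\sigma}$. Compose it with
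\[
\eps_J\otimes z\mapsto\eps_J\sum_\tau z(\tau)\omega(\tau)
\qquad\text{and}\qquad
\eps_J\otimes z\mapsto\eps_J\otimes\sum_\tau z(\tau)\omega(\tau)\,r_{\tau(l)},
\]
where $\tau(l)$ is the colour holding a name from the $l$-th pair. We obtain equivariant chain maps $\phi_0\colon C(\emptyset)\to\Lambda([k])$ and $\phi_l\colon C(\emptyset)\to\Lambda([k])\otimes V$ for $l\in[k]$.
\end{Cons}

\begin{Lem}\label{lem:phi}
These maps vanish on $C(\sigma)$ unless $\sigma$ is admissible. If $\sigma$ is admissible with free colours $E$, the following statements hold on $C(\sigma)$.
\begin{enumerate}
\item The map $\phi_0$ takes values in $\cA(E)$.
\item If the vertex of $\sigma$ of colour $i$ uses the $l$-th pair, then $\phi_l=\phi_0\otimes r_i$.
\item If $\sigma$ does not use the $l$-th pair, then $\phi_l^\circ\coloneqq\phi_l-\phi_0\otimes r_E$ takes values in $\cB(E)$. The sum of these maps $\phi_l^\circ$ is zero.
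\end{enumerate}
\end{Lem}

\begin{proof}
Only the restrictions in degrees above $e$ do not follow at once from the formulas. Let $z\in Z(\sigma')$, where $\sigma'\supseteq\sigma$ has a set $J$ of more than $e$ free colours. By Proposition~\ref{prop:vanishing} the first formula gives zero, and so does the second if $\sigma'$ uses the $l$-th pair. Otherwise the second formula gives a combination of the $r_i$, $i\in J$, whose coefficients sum to zero. Such a vector lies in $V_J$. If $|J|\ge e+2$, each coefficient is itself zero: decompose $z$ according to the vertex of colour $i$ and apply Proposition~\ref{prop:vanishing} again.
\end{proof}

\subsection*{Chain maps on the cube}

\begin{Def}
Write a face of the cube $[0,1]^k$ as $\kappa=(G,U,I)$, where the coordinates in $G$ are $0$, those in $U$ vary, and those in $I$ are $1$. Orient it by $\eps_U$. Then
\[
\partial(G,U,I)=\sum_{i\in U}\pm\bigl((G,U\setminus i,I\cup i)-(G\cup i,U\setminus i,I)\bigr),
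\]
with the same signs as in $\partial\eps_U$. Put
\[
\cY\coloneqq\cA([k])^{\otimes2}\oplus\cB([k])^{\otimes2}.
\]
In the second summand we move both factors $V$ to the right. For a face $\kappa$, set $E=G\cup U$, and let $\cY(\kappa)\subseteq\cY$ consist of the elements
\begin{equation}\label{eq:Y}
\bigl(x_0,\ x_1+x_0\otimes(\Pi-\Pi_E)\bigr),\qquad
x_0\in\bigl(\cA(E)^{\Sigma_G}\bigr)^{\otimes2},\quad x_1\in\bigl(\cB(E)^{\Sigma_G}\bigr)^{\otimes2}.
\end{equation}
A map from the cellular chains of the cube, or of one of its skeleta, to $\cY$ is \emph{carried} if it is $\Sigma_k$-equivariant and sends each $\kappa$ into $\cY(\kappa)$.
\end{Def}

\begin{Rem}\label{rem:Y}
For $G\subseteq E'\subseteq E$, the projector $\Pi_E-\Pi_{E'}$ lies in $(V_E^{\Sigma_G})^{\otimes2}$. It follows that $\cY(\kappa')\subseteq\cY(\kappa)$ whenever $\kappa'$ is a face of $\kappa$. The complex $\cY(\kappa)$ is $2e$-connective unless $\kappa$ is the vertex $\kappa_*=(\emptyset,\emptyset,[k])$. At that vertex it is the line spanned by $(1\otimes1,\,1\otimes1\otimes\Pi)$. The coefficient of this element in the value of a carried map at $\kappa_*$ is called its \emph{mass}.
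\end{Rem}

\begin{Prop}\label{prop:exists}
The protocol yields a carried chain map on the cube with nonzero mass.
\end{Prop}

\begin{proof}
For $S\subseteq[k]$, let $m_S$ be the average of $[u]$ over all orderings $u$ of $S$. By Lemma~\ref{lem:marginal}, deleting the colours outside $S'\subseteq S$ turns $m_S$ into $m_{S'}$. In particular, the coefficients of $m_{[k]}$ sum to $1$. We can therefore choose distinct names $c_1,\ldots,c_k$ such that the facets with exactly these names have total coefficient $\mu\ne0$ in $m_{[k]}$.

Since $q\ge2e+3$, we have $M\ge3k$. Choose $2k$ further distinct names $c'_l$ and $c''_l$. Let $\phi$ and $\psi$ be the maps of Construction~\ref{cons:phi} for the pairs $(c_l,c'_l)$ and $(c_l,c''_l)$, respectively.

Triangulate the cube as the poset of subsets of $[k]$, and define
\[
t(S_0\subset\cdots\subset S_j)\coloneqq\sum_\tau m_{S_j}(\tau)\,\bigl(\tau|_{S_0}\subset\cdots\subset\tau|_{S_j}\bigr)\in C(\emptyset).
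\]
The compatibility of the $m_S$ makes $t$ an equivariant chain map. Let $g$ be the composite of subdivision, the map $t$, the Alexander--Whitney diagonal, and
\[
\Bigl(\phi_0\otimes\psi_0,\ \sum_{l=1}^k\phi_l\otimes\psi_l\Bigr).
\]

Each simplex occurring in $t(G,U,I)$ lies in $C(\sigma)$ for some $\sigma$ with colours $I$, and is fixed pointwise by $\Sigma_G$. The same then holds separately for its front and back faces. It contributes zero unless $\sigma$ is admissible for both systems of pairs, in which case $\sigma$ uses only names $c_l$. Lemma~\ref{lem:phi} then gives
\[
\sum_l\phi_l\otimes\psi_l=\sum_{l\text{ unused}}\phi_l^\circ\otimes\psi_l^\circ
+\phi_0\otimes\psi_0\otimes\Bigl(|E|\,r_E\otimes r_E+\sum_{i\in I}r_i\otimes r_i\Bigr).
\]
The last bracket is $\Pi-\Pi_E$, so $g$ is carried. At $\kappa_*$, a facet contributes $1$ if its names are $c_1,\ldots,c_k$, and $0$ otherwise. Hence the mass is $\mu$.
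\end{proof}

The next statement concerns only linear algebra.

\begin{Prop}\label{prop:zero}
Every carried chain map on the cube has mass zero.
\end{Prop}

\begin{proof}
We compare the given map with an explicit one on the $2e$-skeleton.

For $U\ne\emptyset$, the complex $\cA(U)^{\otimes2}$ is $2e$-connective. So there is an equivariant chain map
\[
\delta\colon\Lambda^{\le2e}([k])\to\cA([k])^{\otimes2}
\qquad\text{with}\qquad
\delta(1)=1\otimes1,\quad \delta(\eps_U)\in\cA(U)^{\otimes2}.
\]
Write $\wedge$ for exterior multiplication, which is a chain map. Then $\wedge\delta$ is the identity, by induction on $|U|$, since $\partial$ is injective on the line spanned by $\eps_U$ for $U\neq\emptyset$. Put
\[
\Gamma(G,U)\coloneqq\sum_{U'\subseteq U}(-1)^{|U'|}(\Pi-\Pi_{G\cup U'}),
\]
so that $\Gamma(G,U)=\Gamma(G,U\setminus i)-\Gamma(G\cup i,U\setminus i)$ for $i\in U$. For $|U|\le2e$, let $g_0(G,U,I)$ have second component $\delta(\eps_U)\otimes\Gamma(G,U)$. Let its first component be $1\otimes1$ if $U=\emptyset$, and $0$ otherwise. By Remark~\ref{rem:Y}, $g_0$ is carried. For $|U|\le2e+1$ we have
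\begin{equation}\label{eq:boundary}
g_0\partial(G,U,I)=\bigl(0,\ \delta(\partial\eps_U)\otimes\Gamma(G,U)\bigr).
\end{equation}
Thus $g_0$ is a chain map on the $2e$-skeleton, and it has mass $1$.

Let $g$ be a carried chain map on the cube, of mass $\mu$. Then $g-\mu g_0$ vanishes at $\kappa_*$. By Remark~\ref{rem:Y}, it has a carried null-homotopy $h$ on the faces of dimension less than $2e$. For a face $\kappa$ of dimension $2e$, let
\[
y(\kappa)\coloneqq[(g-\mu g_0-h\partial)(\kappa)]\in H_{2e}\cY .
\]
This class is represented by a cycle \eqref{eq:Y} in $\cY(\kappa)$. Denote its first component by $y_0(\kappa)\in(\Lambda^eV_E)^{\otimes2}$. Since $g$ extends over the faces $\kappa$ of dimension $2e+1$, for each of them we have
\begin{equation}\label{eq:y}
y(\partial\kappa)=-\mu\,[g_0\partial\kappa].
\end{equation}

\emph{Step 1: if $\dim\kappa=2e$ and $I\ne\emptyset$, then $\wedge y_0(\kappa)=0$.} Here $|G|+|I|=2$. Suppose that $|I|=2$. Then $\Lambda^{2e}V_E=0$ if $e>0$, while $\kappa=\kappa_*$ if $e=0$. For the case $|I|=1$, apply \eqref{eq:y} and \eqref{eq:boundary} to $(\emptyset,U,\{i\})$, where $U=[k]\setminus i$. This gives
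\[
\sum_{j\in U}\pm\wedge y_0(\{j\},U\setminus j,\{i\})=0\qquad\text{in }\Lambda^{2e}V_U .
\]
The group $\Sigma_U$ acts by the sign character both on this line and on the orientation $\eps_U$. Hence the $2e+1$ signed terms are equal. As $2e+1<p$, each is zero.

\emph{Step 2: a functional which kills every $y(\kappa)$.} Recall that $\dim V=2e+1$. Fix $i_0\in[k]$ and $\xi\in V^*$ with $\xi(r_{i_0})\ne0$, and let $\iota_\xi$ denote contraction with $\xi$. Define $\pi\colon H_{2e}\cY\to\Lambda^{2e+1}V$ to be zero on the first summand, and on the second summand $(H_e\cB([k]))^{\otimes2}$ put
\[
\pi(x\otimes x')\coloneqq\iota_\xi\alpha(x)\wedge\alpha(x').
\]
It has the following two properties.
\begin{enumerate}
\item[(a)] If $\alpha(x)$ and $\alpha(x')$ lie in $\Lambda^{e+1}V'$ for one hyperplane $V'\subset V$, then $\pi(x\otimes x')=0$.
\item[(b)] For $x_0\in(\Lambda^eV)^{\otimes2}$, we have $\pi(x_0\otimes r_i\otimes r_i)=(-1)^e\xi(r_i)\,(\wedge x_0)\wedge r_i$.
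\end{enumerate}
Let $\dim\kappa=2e$. If $I=\emptyset$, then $\Sigma_G$ is generated by a reflection of $V$. The invariants of $\Lambda^{e+1}V$ are then $\Lambda^{e+1}(V^{\Sigma_G})$, so $\pi y(\kappa)=0$ by (a). If $i\in I$, decompose $\Pi-\Pi_E$ in \eqref{eq:Y} using \eqref{eq:rankone}. Property (a), with $V'=V_{[k]\setminus i}$, disposes of everything except a multiple of $y_0(\kappa)\otimes r_i\otimes r_i$. That term is killed by (b) and Step~1.

\emph{Step 3: evaluation.} Let $U=[k]\setminus i_0$ and apply $\pi$ to \eqref{eq:y} for the face $(\{i_0\},U,\emptyset)$. By Step~2,
\[
\mu\cdot\pi\bigl(\delta(\partial\eps_U)\otimes\Gamma(\{i_0\},U)\bigr)=0 .
\]
Now $\Gamma(\{i_0\},U)=\Gamma(\emptyset,U)-\Gamma(\emptyset,[k])$, and $\Gamma(\emptyset,U)\in V_U\otimes V_U$. The tensor $\Gamma(\emptyset,[k])$ is $\Sigma_k$-invariant, hence a multiple of $\Pi$. Its trace is
\[
-\sum_{j=1}^k(-1)^j\binom kj(j-1)=-1 .
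\]
By \eqref{eq:rankone}, $\Gamma(\{i_0\},U)$ is therefore a nonzero multiple of $r_{i_0}\otimes r_{i_0}$ modulo $V_U\otimes V_U$. Properties (a) and (b) show that the coefficient of $\mu$ above is a nonzero multiple of
\[
\bigl(\wedge\delta(\partial\eps_U)\bigr)\wedge r_{i_0}=\partial\eps_U\wedge r_{i_0}.
\]
This is not zero, since $\partial\eps_U$ spans $\Lambda^{2e}V_U$ and $r_{i_0}\notin V_U$. Hence $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Propositions~\ref{prop:exists} and~\ref{prop:zero} contradict each other. Hence $R(q+2e+2)\ge2q+3e+2$ whenever $2e+2<p$, which is the assertion for even $b\ge2$. The case $b=0$ is the lower bound of \cite{CR10}. The case of odd $b$ follows from Lemma~\ref{lem:monotone}.
\end{proof}

\section{Exact values}

\begin{Rem}\label{rem:density}
Fix $s$, and suppose that $s_p(m)<s$ for some prime $p$, where $s\le m\le x$. If $p^2\le m$, then $m$ is a sum of fewer than $s$ powers of a prime $p\le\sqrt x$. There are $O(\sqrt x\log^sx)$ such integers. Otherwise $m=ap+c$ with $1\le a<s$ and $0\le c<s$, which leaves $O(x/\log x)$ possibilities. Thus $D(m)\ge s$ for almost all $m$.
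\end{Rem}

\begin{proof}[Proof of the Main Theorem]
The lower bound holds for every prime $q>b$, by Theorem~\ref{thm:lower}. For the upper bound, put $n=q+b$ and $s=1+\lfloor b/2\rfloor$. By Theorem~\ref{thm:upper}, it suffices to show that $\Theta(n)\ge s$ for almost all primes $q$.

Call a prime $q>b$ \emph{exceptional} if $s_p(q+j)<s$ for some $1\le j\le b$ and some prime $p\ne q$. By Remark~\ref{rem:density}, all but $O(\sqrt x\log^sx)$ of the exceptional primes $q\le x$ have the form $q=ap+(c-j)$, with $a$, $c$ and $j$ bounded. Here $c\ne j$, since $q$ is a prime different from $p$. For fixed $a\geq1$ and $i\ne0$, Brun's sieve shows that there are $O(x/\log^2x)$ primes $p\le x$ with $ap+i$ prime \cite[Chapter 2]{HR}. The exceptional primes therefore have relative density zero.

Let $q>b$ be a prime which is not exceptional, so that $D(q+j)\ge\min(s,1+j)$ for $1\le j\le b$. We check that $D(n-k)+\lfloor k/2\rfloor\ge s$ for all $0\le k\le n$. For $k<b$, this follows by taking $j=b-k$. For $b\le k<n$, it follows from $D(n-k)\ge1$. For $k=n$, it follows from $q\ge2$.

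Finally, taking $b=2s-2$ gives $R(n)=2n-s$ for infinitely many $n$.
\end{proof}

\end{document}
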